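\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\meas}{meas}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Lattice point counting in convex bodies with rotational symmetry
in dimensions four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
Let $\cB\subset\R^d$ be a convex body with smooth boundary of positive curvature, and put
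\[
\cE_\cB(R)=\#(\Z^d\cap R\cB)-\vol(\cB)R^d .
\]
A conjecture attributed to M\"uller \cite[\textit{Monatsh. Math.}, 1999]{Mul99} predicts
$\cE_\cB(R)=O(R^{d-2})$ for $d\ge5$, and $O(R^{d-2+\ep})$ for $d=3,4$. We show that it is
false for $d=5$, and we find the correct bound for bodies of revolution. All such bodies in
$\R^5$ satisfy $\cE_\cB(R)=O(R^3\log\log R)$. The factor $\log\log R$ can be dropped if the
boundary is real-analytic, but it occurs, with both signs, for a $C^\infty$ body obtained by
rounding off a paraboloid studied by Chamizo and Pastor. We also prove the conjectured
exponent $d-2$ for $SO(3)$-invariant bodies in $\R^5$ and for
$SO(2)\times SO(2)$-invariant bodies in $\R^4$ and $\R^5$. For these classes this improves
the bounds of Guo \cite[\textit{Acta Arith.}, 2012]{Guo12} by a power of $R$.

\section{Introduction}

The circle problem of Gauss asks how closely the number of lattice points in a large disc
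follows its area. The same question can be put for any convex body. Let $\cK_d$ be the class
of compact convex sets in $\R^d$ which contain the origin in their interior and have a
$C^\infty$ boundary of everywhere positive Gaussian curvature. For $\cB\in\cK_d$ the error
term is
\begin{equation}\label{disc}
\cE_\cB(R):=\#(\Z^d\cap R\cB)-\vol(\cB)R^d .
\end{equation}
For the unit ball it has jumps of size at least a constant times $R^{d-2}$. For every
ellipsoid it is $O(R^{d-2})$ once $d\ge5$. This is due to Bentkus and G\"otze \cite{BG97}
for $d\ge9$ and to G\"otze \cite{Got04} in general.

For arbitrary $\cB\in\cK_d$, Hlawka \cite{Hla50} proved
$\cE_\cB(R)=O(R^{d-2+2/(d+1)})$. The exponent was lowered by Kr\"atzel and Nowak
\cite{KN91}, by M\"uller \cite{Mul99} and by Guo \cite{Guo12}. In the dimensions which
concern us, Guo's result is
\begin{equation}\label{guo}
|\cE_\cB(R)|\lesssim
\begin{cases}
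R^{2+\frac{9}{26}}, & d=4,\\
R^{3+\frac{48}{179}}, & d=5 .
\end{cases}
\end{equation}
It has been expected that no body in $\cK_d$ behaves much worse than the ball.

\begin{conjecture}\label{conj}
Let $\cB\in\cK_d$. Then $\cE_\cB(R)=O(R^{d-2})$ if $d\ge5$, and
$\cE_\cB(R)=O_\ep(R^{d-2+\ep})$ for every $\ep>0$ if $d=3,4$.
\end{conjecture}

This is stated in \cite[\S1]{Guo12}, and for $d\ge5$ in \cite{ISS02}. The recent survey
\cite[Conjecture 2]{Sch26} lists it as open and attributes it to M\"uller \cite{Mul99}.

More is known when the body has symmetry. Chamizo \cite{Cha98} obtained the exponent
$11/8$ for bodies of revolution in $\R^3$, under a condition on the generatrix. In higher
dimensions one may cut a body of revolution into balls and add up their error terms. For
$d\ge6$ this gives $O(R^{d-2})$. For $d=5$, with Walfisz's estimate \cite{Wal63} for the
four-dimensional ball, it gives
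\begin{equation}\label{wal}
|\cE_\cB(R)|\lesssim R^3(\log R)^{2/3}.
\end{equation}

The work closest to ours is that of Chamizo and Pastor \cite{CP} on the double paraboloids
$\{|y|\le c-Q(x)\}$, with $c$ and the positive definite form $Q$ rational. They proved the
bound $O(R^{d-2+\ep})$ for these sets. By counting points on the boundary they also showed
that for $d=5$ the error term is $\Omega(R^3\sqrt{\log\log R})$; see \cite[\S5]{CP}. A double
paraboloid has an edge, so it does not belong to $\cK_d$.

\subsection{Main results}

We say that $\cB$ is \emph{$SO(k)$-invariant} if it is preserved by all rotations of the
first $k$ coordinates. For $k=d-1$ we call it a \emph{body of revolution}. It is
\emph{$SO(2)\times SO(2)$-invariant} if it is preserved by independent rotations of the
$(x_1,x_2)$-plane and the $(x_3,x_4)$-plane. Our first result disproves
Conjecture \ref{conj} and replaces \eqref{wal} by the best possible bound.

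\begin{theorem}\label{thm1}
\textup{(i)} Let $\cB\in\cK_5$ be a body of revolution and $R\ge10$. Then
\[
|\cE_\cB(R)|\lesssim_\cB R^3\log\log R .
\]
If $\partial\cB$ is real-analytic, then $|\cE_\cB(R)|\lesssim_\cB R^3$.

\textup{(ii)} There is a centrally symmetric body of revolution $\cB\in\cK_5$ such that
\[
\liminf_{R\to\infty}\frac{\cE_\cB(R)}{R^3\log\log R}<0<
\limsup_{R\to\infty}\frac{\cE_\cB(R)}{R^3\log\log R}.
\]
\end{theorem}

The second result gives the conjectured exponent for bodies with less symmetry.

\begin{theorem}\label{thm2}
Let $R\ge10$.

\textup{(i)} If $\cB\in\cK_5$ is $SO(3)$-invariant, then
$|\cE_\cB(R)|\lesssim_{\cB,\ep}R^{3+\ep}$ for every $\ep>0$.

\textup{(ii)} If $d\in\{4,5\}$ and $\cB\in\cK_d$ is $SO(2)\times SO(2)$-invariant, then
$|\cE_\cB(R)|\lesssim_\cB R^{d-2}\log^2R$.
\end{theorem}

\begin{remark}
(1) The source of the large values in Theorem \ref{thm1}(ii) is the one found by Chamizo
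and Pastor. A positive proportion of their boundary points survives when the edge is rounded
off, so the mere failure of $O(R^3)$ can be extracted from their argument. This consequence
seems not to have been noticed. The two signs, and the matching upper bound for all bodies
of revolution, need the estimates of \S\ref{sec:psi}.

(2) The ball shows that the exponent $d-2$ in Theorem \ref{thm2} is optimal. We know of no
earlier bound for these two classes better than \eqref{guo}. Adding up the error terms of
the slices is not enough here. In case (i), Heath-Brown's exponent $21/16$ for the sphere
problem \cite{HB99} would give only $R^{3+5/16+\ep}$.

(3) We do not prove the bound $O(R^{d-2+\ep})$ for general bodies, and our counterexample
says nothing about Conjecture \ref{conj} in dimensions other than five.
\end{remark}

\subsection{The methods}

The papers \cite{Hla50,KN91,Mul99,Guo12} apply Poisson summation in all variables. We
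instead slice the body into Euclidean balls and insert an arithmetic expansion of their
error terms. This leaves sums of periodic functions, which must be estimated uniformly in
the period $q$. Mao and Yang \cite{MY26} used a reduction of this kind, together with van
der Corput's derivative tests, for Cygan--Kor\'anyi balls.

In our situation the squared radius $G$ of the slices is not explicit. Positive curvature
does not prevent it from being linear on an interval, and there no derivative test applies.
For Theorem \ref{thm1} we therefore divide the axis into curved and flat blocks. On a curved
block the second derivative test makes the sum over $q$ converge. On a flat block that sum
is controlled by the divisors of the numerator of a rational approximation to $G'$. This is
where $\log\log R$ comes from.

Theorem \ref{thm2}(i) rests on a mean value estimate for a double exponential sum at Farey
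fractions (Lemma \ref{lem:mean}). We difference along the level curves of one partial
derivative of $G$. This allows us to combine cancellation in one variable with the divisor
bound for the average over the fractions. The divisor bound is used much as in Br\"udern's
pruning lemma \cite{Bru88}. For Theorem \ref{thm2}(ii) we write the error term as a pairing
of two copies of the error term of the circle problem, and estimate it by Cauchy--Schwarz
in the Sobolev space $\dot H^{1/2}$.

\medskip
We write $[u]$ for the integer part of $u$, and put $\psi(u)=u-[u]-\frac12$,
$e(u)=e^{2\pi iu}$ and $u_+=\max\{u,0\}$. The sum of the divisors of $n$ is $\sigma(n)$, and
$r_k(n)$ is the number of representations of $n$ as a sum of $k$ squares. With $\omega_k$
the volume of the unit ball in $\R^k$, let
\[
\cN_k(u):=\#\{x\in\Z^k:|x|^2\le u\},\qquad P_k(u):=\cN_k(u)-\omega_ku_+^{k/2}
\qquad(u\in\R).
\]
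Both $f\lesssim g$ and $f=O(g)$ mean $|f|\le Cg$, and $f\sim g$ means
$f\lesssim g\lesssim f$. Constants may depend on $\cB$, on $\ep$ and on fixed cut-off
functions. In the proofs $R$ is taken large and $\ep$ small.

\section{Proof of the main results}

\subsection{Slicing}\label{sec:slice}

\begin{lemma}\label{lem:prof}
Let $\cB\in\cK_d$ be $SO(k)$-invariant, $2\le k<d$, and let
$D=\{y\in\R^{d-k}:(0,y)\in\cB\}$. Then
\[
\cB=\{(x,y)\in\R^k\times\R^{d-k}:|x|^2\le g(y)\},
\]
where $g\in C^\infty(\R^{d-k})$ is positive in the interior of $D$, negative off $D$, and
constant outside a compact set. Moreover $\nabla g\ne0$ on $\partial D$, and for $y\in D$ the
Hessian of $g$ at $y$ is negative definite on $\nabla g(y)^\perp$. If $\partial\cB$ is
real-analytic, $g$ can be taken real-analytic near $D$.
\end{lemma}

\begin{proof}
Let $F$ be the gauge function of $\cB$. Away from the origin $F(se_1,y)$ is smooth and even
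in $s$. By Whitney's theorem on even functions \cite{Whi43} it equals $\Phi(s^2,y)$ with
$\Phi(u,y)$ smooth. In the analytic case power series show that $\Phi$ is analytic.

We have $\partial_u\Phi>0$ on the boundary. Indeed, let $(se_1,y)\in\partial\cB$. If $s>0$,
then $F(0,y)<1$ by strict convexity, so the convex function $F(\cdot\,e_1,y)$ has positive
derivative at $s$. If $s=0$, then $e_1$ is a tangent vector, and
$2\partial_u\Phi=\partial_1^2F>0$ by the curvature assumption.

The implicit function theorem now solves $\Phi(u,y)=1$ as $u=g(y)$, with $g$ smooth (or
analytic) up to $\partial D$. There $g=0$, and $\nabla g\neq0$ because $\nabla F\neq0$. So $g$
has an extension of the stated kind. Finally, $|x|^2-g(y)$ is a defining function of $\cB$,
so its Hessian is positive definite on tangent vectors. The vector $(0,\xi)$ is tangent
whenever $\xi\perp\nabla g(y)$.
\end{proof}

Let $m\in\{1,2\}$, and let $f\in C^1_c(\R^m)$ have integrable weak second derivatives. Then
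\begin{equation}\label{quad}
\Big|\sum_{y\in\Z^m}f(y)-\int f\Big|\lesssim\|\nabla^2f\|_{L^1}.
\end{equation}
For smooth $f$ and $m=2$, Euler's summation formula expresses the difference as the integral
of $\psi(y_1)\partial_1f+\psi(y_2)\partial_2f+\psi(y_1)\psi(y_2)\partial_1\partial_2f$, and
we integrate the first two terms by parts. The case $m=1$ is simpler, and general $f$ are
reached by mollification.

From now on $G(y):=R^2g(y/R)$. Let $d=5$ and $k\in\{3,4\}$. Since $\nabla g\ne0$ on
$\partial D$, the second derivatives of $g_+^{k/2}$ are integrable, and
$\|\nabla^2G_+^{k/2}\|_{L^1}\lesssim R^3$. The number of lattice points in $R\cB$ is
$\sum_y\cN_k(G(y))$, so \eqref{quad} gives
\begin{equation}\label{slice}
\cE_\cB(R)=\sum_{y\in\Z^{5-k}}P_k(G(y))+O(R^3).
\end{equation}

\subsection{The four-dimensional ball}

We need two standard tools. Let $I$ be an interval of length at most $\ell$, where
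$\ell\ge1$, and let $f$ be real-valued on $I$. The Erd\H{o}s--Tur\'an inequality
\cite[Chapter 1]{Mon94} gives, for every integer $W\ge1$,
\begin{equation}\label{ET}
\Big|\sum_{n\in I}\psi(f(n))\Big|\lesssim\frac{\ell}{W}
+\sum_{a=1}^W\frac1a\Big|\sum_{n\in I}e(af(n))\Big| .
\end{equation}
Van der Corput's $k$-th derivative test \cite[Theorem 8.20]{IK04} states that if $k\ge2$ and
$|f^{(k)}|\sim\Lambda$ on $I$, then
\begin{equation}\label{ktest}
\Big|\sum_{n\in I}e(f(n))\Big|\lesssim\ell\Lambda^{\kappa}+\ell^{1-2^{2-k}}\Lambda^{-\kappa},
\qquad\kappa=\frac1{2^k-2}.
\end{equation}
Taking $k=2$ and $W=\lceil\Lambda^{-1/3}\rceil$ we get the following bound, which is trivial
for $\Lambda>1$:
\begin{equation}\label{psi2}
\Big|\sum_{n\in I}\psi(f(n))\Big|\lesssim\ell\Lambda^{1/3}+\Lambda^{-1/2}
\qquad\text{if }|f''|\sim\Lambda\text{ on }I .
\end{equation}

The next lemma is a truncation of a classical formula; cf.\ \cite{Wal63}. Put
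$Y:=R^{1/20}$.

\begin{lemma}\label{lem:P4}
For $0\le u\lesssim R^2$,
\begin{equation}\label{P4}
P_4(u)=-8u\sum_{q\le Y}\frac1q\Big(\psi\Big(\frac uq\Big)-\psi\Big(\frac u{4q}\Big)\Big)
+O(R^2).
\end{equation}
\end{lemma}

\begin{proof}
This is trivial for $u\le R$, so let $u>R$. By Jacobi's formula,
\[
\cN_4(u)=1+8\sum_{n\le u}\sigma(n)-32\sum_{n\le u/4}\sigma(n).
\]
For $v\in\{u,u/4\}$ we have
\[
\sum_{n\le v}\sigma(n)=\frac12\sum_{q\le v}
\Big(\Big(\frac vq-\psi\Big(\frac vq\Big)\Big)^2-\frac14\Big)
=\frac{\pi^2v^2}{12}-v\sum_{q\le v}\frac1q\psi\Big(\frac vq\Big)+O(v).
\]
As $\omega_4=\pi^2/2$, it remains to show that $\sum_{Y<q\le v}q^{-1}\psi(v/q)=O(1)$.

Let $Y\le Q\le v$ and let $I\subset(Q,2Q]$ be an interval. If $Q\ge v^{1/2}$, then
\eqref{psi2} gives
\[
\frac1Q\Big|\sum_{q\in I}\psi(v/q)\Big|\lesssim\frac{v^{1/3}}Q+\Big(\frac Qv\Big)^{1/2}.
\]
If $Q<v^{1/2}$ and $1\le a\le Q$, choose $k$ with $Q^{-3/2}\le avQ^{-k-1}<Q^{-1/2}$. Since
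$Q^2<av\lesssim Q^{41}$, we have $2\le k\le42$. As $2^{2-k}\ge2\kappa$, the test
\eqref{ktest} yields $\sum_{q\in I}e(av/q)\lesssim Q^{1-\kappa/2}$. By \eqref{ET} with
$W=[Q]$ it follows that $Q^{-1}\sum_{q\in I}\psi(v/q)\lesssim Q^{-c}$ for an absolute $c>0$.
Partial summation and a sum over dyadic $Q$ complete the proof.
\end{proof}

\subsection{Estimates of the $\psi$-sum}\label{sec:psi}

Let $\cB\in\cK_5$ be a body of revolution, so that $D$ is an interval. A \emph{block} is a
set $I$ of $\ell:=[R^{1/3}]$ consecutive integers in $RD$. It is \emph{flat} if
$|G''|<R^{-1/2}$ throughout its convex hull, and \emph{curved} otherwise. Put
\[
T_I^\pm(q):=\sum_{n\in I}\psi\Big(\pm\frac{G(n)}q\Big).
\]

\begin{lemma}\label{lem:block}
For either sign,
\[
\sum_{q\le4Y}\frac{|T_I^\pm(q)|}q\lesssim
\begin{cases}
\ell, & I\text{ curved},\\
\ell\log\log R, & I\text{ flat}.
\end{cases}
\]
\end{lemma}

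\begin{proof}
The function $G''(y)=g''(y/R)$ varies by $O(R^{-2/3})$ on the hull of $I$. If $I$ is curved,
it follows that $|G''|\sim\lambda$ there, for some $R^{-1/2}\le\lambda\lesssim1$. By
\eqref{psi2},
\[
|T_I^\pm(q)|\lesssim\ell q^{-1/3}+q^{1/2}R^{1/4}.
\]
The sum in the lemma is therefore $O(\ell+Y^{1/2}R^{1/4})=O(\ell)$.

Now let $I$ be flat. Then $G'$ varies by at most $R^{-1/6}\le Y^{-2}$ on its hull. By
Dirichlet's theorem there are coprime integers $m,b$ with $1\le b\le Y$ and
\[
\Big|G'(y)-\frac mb\Big|\le\frac2{bY}\qquad\text{on the hull of }I .
\]
Lemma \ref{lem:prof} shows that $|g'|+|g''|\gtrsim1$ on $D$. Hence $|G'|\sim R$ on a flat
block, and so $1\le|m|\lesssim R^2$.

Fix $q\le4Y$. The fraction $m/(bq)$ has reduced denominator $h=bq/(m,q)$. If
$n,\dots,n+h-1$ lie in $I$, then
\[
\frac{G(n+j)}q=\frac{G(n)}q+\frac{jm}{bq}+O\Big(\frac1Y\Big),\qquad0\le j<h .
\]
Without the error term these points form, modulo $1$, a translate of $h^{-1}\Z/\Z$, and so
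do their negatives. The sum of $\psi$ over such a translate is $O(1)$. The error term
changes each value of $\psi$ by $O(1/Y)$, except at $O(1+h/Y)$ points near an integer. Thus
$h$ consecutive terms of $T_I^\pm(q)$ add up to $O(1+h/Y)$. Since
$h\le4Y^2\lesssim\ell/Y$, we obtain
\[
|T_I^\pm(q)|\lesssim\frac\ell h+\frac\ell Y+h\lesssim\ell\Big(\frac{(m,q)}q+\frac1Y\Big).
\]
The integer $m$ does not depend on $q$, and
\[
\sum_{q\ge1}\frac{(m,q)}{q^2}\le\sum_{r\mid m}\sum_{j\ge1}\frac r{(rj)^2}
=\zeta(2)\frac{\sigma(|m|)}{|m|}\lesssim\log\log R .
\]
This proves the second case.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Insert \eqref{P4} into \eqref{slice}. Divide $\Z\cap RD$ into blocks, discarding fewer than
$\ell$ integers, and choose a point $n_I$ in each block $I$. The weight $G(n)$ equals
$G(n_I)+O(R\ell)$ on $I$. Discarding those integers and freezing the weight cost
$O(R^2\ell\log R)$ in all. Hence
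\begin{equation}\label{Eblock}
\cE_\cB(R)=-8\sum_IG(n_I)\sum_{q\le Y}\frac{T_I^+(q)-T_I^+(4q)}q+O(R^3).
\end{equation}
There are $O(R/\ell)$ blocks. At most $O(\mu(R)R/\ell)$ of them are flat, where
\[
\mu(R):=\meas\{y\in D:|g''(y)|<R^{-1/2}\}.
\]
By Lemma \ref{lem:block},
\begin{equation}\label{Emu}
|\cE_\cB(R)|\lesssim R^3\big(1+\mu(R)\log\log R\big).
\end{equation}
This proves the first assertion of (i). Suppose that $g$ is analytic near $D$. Since
$g''<0$ at the maximum of $g$, the zeros of $g''$ in $D$ are finite in number and of finite
order. Then $\mu(R)\lesssim R^{-c}$ for some $c>0$, and the second assertion follows.

\medskip
We turn to (ii). Let $\rho\in C^\infty(\R)$ be even, positive on $(-\frac12,\frac12)$, zero
elsewhere, and of integral $1$. Define
\[
g(y):=1-\int|y-s|\rho(s)\,ds,\qquad\cB:=\{(x,y)\in\R^4\times\R:|x|^2\le g(y)\}.
\]
Then $g$ is smooth and even, $g''=-2\rho$, and $g(y)=1-|y|$ for $|y|\ge\frac12$. So
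$D=[-1,1]$, and only the values of $g$ near $D$ matter below.

The function $|x|^2-g(y)$ is convex and negative at the origin, so its gradient does not
vanish on $\partial\cB$. Its Hessian form at a vector $(\xi,\tau)$ is
$2|\xi|^2+2\rho(y)\tau^2$. This is positive definite if $|y|<\frac12$. If $|y|\ge\frac12$, a
tangent vector satisfies $|\tau|=2|x\cdot\xi|$, so a non-zero one has $\xi\ne0$, and the form
is again positive on it. Therefore $\cB\in\cK_5$.

Let $R$ run through the integers $\prod_{3\le p\le X}p$, with $p$ prime and $X\to\infty$. By
the estimates of Mertens and Chebyshev, $\sigma(R)\gtrsim R\log\log R$. We have
\begin{equation}\label{lin}
G(n)=R(R-|n|)\qquad\text{for }R/2\le|n|\le R .
\end{equation}
Write $\cE_\cB(R-)$ for the left limit. The jump of $\cE_\cB$ at $R$ is the number of lattice
points on $\partial(R\cB)$, which we count as in \cite[\S5]{CP}. For odd $j$ one has
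$r_4(Rj)=8\sigma(Rj)\ge8j\sigma(R)$. Thus
\begin{equation}\label{jump}
\cE_\cB(R)-\cE_\cB(R-)\ge\sum_{\substack{1\le j\le R/2\\ j\text{ odd}}}r_4(Rj)
\gtrsim R^2\sigma(R)\gtrsim R^3\log\log R .
\end{equation}
To obtain both signs it suffices to prove that
\begin{equation}\label{mid}
\cE_\cB(R)+\cE_\cB(R-)=o(R^3\log\log R).
\end{equation}

The quantity $\cE_\cB(R-)$ is given by \eqref{slice} with $P_4$ replaced by its left limit.
The left limit of $\psi$ at $u$ is $-\psi(-u)$. So \eqref{Eblock} holds for $\cE_\cB(R-)$ with
$-T_I^-$ in place of $T_I^+$, and for the left side of \eqref{mid} with $T_I^+-T_I^-$ in that
place.

By Lemma \ref{lem:block} the curved blocks contribute $O(R^3)$. Next let $I$ lie in
$\{|n|\ge R/2\}$. The sum of $\psi(Rj/q)-\psi(-Rj/q)$ over $q$ consecutive integers $j$ is
zero. By \eqref{lin} we get $T_I^+(q)-T_I^-(q)=O(q)$, so these blocks contribute
$O(R^3Y/\ell)=O(R^3)$. The number of remaining flat blocks is
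\[
\lesssim1+\frac R\ell\meas\{|y|<\tfrac12:2\rho(y)<R^{-1/2}\}=o(R/\ell),
\]
and by Lemma \ref{lem:block} they contribute $o(R^3\log\log R)$. This proves \eqref{mid}, and
with it Theorem \ref{thm1}.\qed

\subsection{Theta series}

For discs and three-dimensional balls we use a Fourier integral in place of \eqref{P4}. Fix a
non-negative $\eta\in C_c^\infty((-1,1))$ of integral $1$. For $k\in\{2,3\}$ put
$p_k:=P_k*\eta$ and
\[
L_k(t):=\int p_k(u)e^{-2\pi zu}\,du,\qquad z=R^{-2}+it .
\]
The function $p_k$ vanishes on $(-\infty,-1]$, and Fourier inversion gives
\begin{equation}\label{inv}
p_k(u)=e^{2\pi u/R^2}\int L_k(t)e(tu)\,dt .
\end{equation}

\begin{lemma}\label{lem:theta}
If $|t|\le1/R$, then $|L_k(t)|\lesssim R^{k/2+1}$. If $|t|>1/R$, then $t=a/q+\beta$ with
$(a,q)=1$, $a\ne0$, $1\le q\le R$ and $|\beta|\le1/(qR)$, and
\[
|L_k(t)|\lesssim\frac q{|a|}\Big(1+\frac{|a|}q\Big)^{-2}
\frac{R^k}{q^{k/2}(1+R^2|\beta|)^{k/2}} .
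\]
\end{lemma}

\begin{proof}
With $\theta(z)=\sum_{n\in\Z}e^{-2\pi zn^2}$, termwise integration gives
\[
L_k(t)=\frac{\theta(z)^k-(2z)^{-k/2}}{2\pi z}\int\eta(u)e^{-2\pi zu}\,du .
\]
The last integral is $O((1+|t|)^{-2})$. Let $t=a/q+\beta$ with $(a,q)=1$, $q\le R$ and
$|\beta|\le1/(qR)$, and put $z'=R^{-2}+i\beta$. By Poisson summation,
\[
\theta(z)=\frac1{q\sqrt{2z'}}\sum_{m\in\Z}\exp\Big(-\frac{\pi m^2}{2q^2z'}\Big)
\sum_{r\bmod q}e\Big(\frac{mr-ar^2}q\Big),
\]
and $\operatorname{Re}(1/(q^2z'))=(qR|z'|)^{-2}\ge\frac12$.

If $|t|\le1/R$ we take $a=0$ and $q=1$. The term $m=0$ cancels $(2z)^{-k/2}$, and
\[
|L_k(t)|\lesssim|z|^{-k/2-1}\exp\Big(-\frac{\pi}{2(R|z|)^2}\Big)\lesssim R^{k/2+1}.
\]
If $|t|>1/R$, Dirichlet's theorem supplies $a/q$, and necessarily $a\ne0$. Then
$|t|\sim|a|/q$. The Gauss sums above are at most $\sqrt{2q}$ in modulus, so
$|\theta(z)|\lesssim(q|z'|)^{-1/2}$. Also $|z|^{-1/2}\le R^{1/2}\lesssim(q|z'|)^{-1/2}$. The
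second bound follows.
\end{proof}

\subsection{A mean value over Farey fractions}

Let $\cB\in\cK_5$ be $SO(3)$-invariant, so that $D\subset\R^2$. In this subsection subscripts
on $g$ and $G$ denote partial derivatives. Call an open disc $U$ \emph{admissible} if
$\overline U$ has a neighbourhood $U'$ with the following properties:
\begin{itemize}
\item $|g_{11}|\sim1$ on $U'$, and $\Theta(y):=(g_1(y),y_2)$ is a diffeomorphism of $U'$ onto
a bounded open rectangle with sides parallel to the axes;
\item on this rectangle $\tilde g:=g\circ\Theta^{-1}$ satisfies either
$|\partial_2\tilde g|\gtrsim1$ throughout, or $|\partial_2^2\tilde g|\gtrsim1$ throughout.
\end{itemize}

\begin{lemma}\label{lem:adm}
Each point of $D$ lies in an admissible disc, after a change of variables in $GL_2(\Z)$ which
depends on the point.
\end{lemma}

\begin{proof}
By the inverse function theorem it is enough to arrange that $g_{11}$, and one of
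$\partial_2\tilde g$, $\partial_2^2\tilde g$, are non-zero at the point. Let $\mathsf H$ be the
Hessian of $g$ there. Note that
$(\partial_2\tilde g)\circ\Theta=(g_2g_{11}-g_1g_{12})/g_{11}$.

If $\nabla g=0$, then $\mathsf H$ is negative definite by Lemma \ref{lem:prof}. So
$g_{11}\ne0$, and $\partial_2^2\tilde g=\det\mathsf H/g_{11}\ne0$ at the point.

Let $\nabla g\ne0$. In a basis of $\Z^2$ with first vector $\xi$, we have
$g_{11}=\xi\cdot\mathsf H\xi$ and $g_2g_{11}-g_1g_{12}=\pm\det(\mathsf H\xi,\nabla g)$. For a
non-zero real vector $\xi\perp\nabla g$ the first expression is non-zero by
Lemma \ref{lem:prof}. Then $\mathsf H\xi$ is not parallel to $\nabla g$, so the second is
non-zero too. Both remain non-zero for a primitive integer vector of nearly the same
direction.
\end{proof}

Fix an admissible $U$ and a real-valued $w\in C_c^\infty(U)$, and put
\[
S(t):=\sum_{y\in\Z^2}w(y/R)\,e(tG(y)).
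\]

\begin{lemma}\label{lem:mean}
Let $1\le Q\le R$, $A\ge1$ and $|\beta|\le1/(QR)$. Then
\[
\sum_{Q\le q<2Q}\ \sum_{A\le a<2A}\Big|S\Big(\frac aq+\beta\Big)\Big|^2\lesssim AR^{4+3\ep}.
\]
\end{lemma}

\begin{proof}
Choose a non-negative $\nu\in C_c^\infty((\frac12,3))$ equal to $1$ on $[1,2]$. We bound the
sum with the weight $\nu(a/A)$ attached to $a$. The points $t=a/q+\beta$ which occur satisfy
\begin{equation}\label{trange}
\frac A{8Q}\le t\le\frac{4A}Q .
\end{equation}
Put $A_*:=\min\{A,Q\}$ and $H:=Q/(8A_*)$. For $v\in\Z^2$ let $\Delta_v(y):=G(y+v)-G(y)$.

\smallskip
\emph{Step 1: differencing.} Let $\phi\in C_c^\infty((-\frac12,\frac12))$ be real and of
integral $1$. Then
\[
S(t)=\frac1{HA_*}\iint\sum_yw\Big(\frac yR\Big)\phi\Big(\frac{G_1(y)-\xi}H\Big)
\phi\Big(\frac{y_2-\tau}{A_*}\Big)e(tG(y))\,d\xi\,d\tau .
\]
Here $\xi$ and $\tau$ range over intervals of length $O(R)$. We apply Cauchy--Schwarz and
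expand the square. With $K(s)=\int\phi(r+s)\phi(r)\,dr$, this gives
\begin{equation}\label{diff}
|S(t)|^2\lesssim\frac{R^2}Q\sum_{y,v}w\Big(\frac yR\Big)w\Big(\frac{y+v}R\Big)
K\Big(\frac{\partial_1\Delta_v(y)}H\Big)K\Big(\frac{v_2}{A_*}\Big)e(t\Delta_v(y)).
\end{equation}

\smallskip
\emph{Step 2: summation over $y_1$.} Let $\chi\in C_c^\infty((-2,2))$ equal $1$ on $[-1,1]$.
We claim that inserting the factor $\chi(R^{-\ep}\partial_1\Delta_v(y))$ changes the sum in
\eqref{diff} by $O(R^{-10})$.

If $H\le R^\ep$ nothing changes, since $K$ is supported in $(-1,1)$. Otherwise $A_*=A$, and
$tH\le\frac12$ by \eqref{trange}. Write
\[
1-\chi(s/R^\ep)=\sum_X\chi_0(s/X),\qquad \chi_0(s):=\chi(s/2)-\chi(s),
\]
where $X=2^iR^\ep$, $i\ge0$. The function $\chi_0$ is supported in $1\le|s|\le4$, so only
$X\le H$ contribute.

Fix $v$, $y_2$ and $X$. Let $W(y_1)$ be the weight in \eqref{diff} multiplied by
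$\chi_0(\partial_1\Delta_v(y)/X)$, and suppose that $W\not\equiv0$. We have
\[
\partial_1\Delta_v(y)=\int_0^1(v_1g_{11}+v_2g_{12})\Big(\frac{y+sv}R\Big)\,ds .
\]
On the convex set $U$ the function $g_{11}$ has constant sign and $|g_{11}|\sim1$. As
$|v_2|\le A$, it follows that $|v|\lesssim A+X$. Put $Z:=RX/(A+X)\le R$. For $j\ge2$,
\[
|\partial_1^j\Delta_v|\lesssim_j|v|R^{1-j}\lesssim XZ^{1-j}.
\]
Consequently $W^{(j)}\lesssim_jZ^{-j}$ for all $j\ge0$. On the support of $W$ the phase
$f(y_1):=t\Delta_v(y)$ satisfies
\[
tX\le|f'|\le\tfrac12,\qquad|f^{(j)}|\lesssim_jtXZ^{1-j}\quad(j\ge2).
\]
In particular $|f'-m|\ge tX\max\{1,|m|\}$ for every $m\in\Z$. Moreover, by \eqref{trange} and
$Q\le R$,
\[
tXZ\gtrsim\frac{AX^2}{A+X}\gtrsim X\ge R^\ep .
\]
Poisson summation and $j$ integrations by parts now give
\[
\sum_{y_1}W(y_1)e(f(y_1))=\sum_{m}\int W(s)e(f(s)-ms)\,ds
\lesssim_jR\sum_m\big(R^\ep\max\{1,|m|\}\big)^{-j}.
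\]
There are $O(R^4)$ choices of $(v,y_2,X)$, so a large $j$ proves the claim.

The inserted factor does not depend on $t$. Let $\mathcal P$ be the set of pairs
$(y,v)\in\Z^2\times\Z^2$ with
\[
y,\,y+v\in RU,\qquad|v_2|\le A_*,\qquad|\partial_1\Delta_v(y)|\le2R^\ep .
\]
Summing \eqref{diff} over $a$ and $q$, we see that the sum in the lemma is
\begin{equation}\label{red}
\lesssim A+\frac{R^2}Q\sum_{(y,v)\in\mathcal P}F(\Delta_v(y)),\qquad
F(\Delta):=\sum_{Q\le q<2Q}\Big|\sum_a\nu\Big(\frac aA\Big)e\Big(\frac{a\Delta}q\Big)\Big| .
\end{equation}

\smallskip
\emph{Step 3: summation over the fractions.} Put $J:=Q/A\le R$. By Poisson summation in $a$,
\[
F(\Delta)\lesssim A\sum_{Q\le q<2Q}\sum_{j\in\Z}\Big(1+\frac{|jq-\Delta|}J\Big)^{-2}.
\]
Let $|\Delta|\lesssim R^2$. An integer $n\ne0$ has $O(|n|^{\ep/2})$ representations $n=jq$,
and $|n|\lesssim R^2(1+|n-\Delta|/J)$. So the terms with $j\ne0$ contribute
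$O(AR^\ep(1+J))$. The terms with $j=0$ contribute $O(AQ)$ in any case, and
$O(AQJ/R)=O(Q)$ if $|\Delta|>R$. Thus
\begin{equation}\label{Fb}
F(\Delta)\lesssim R^\ep(A+Q)+AQ\,\mathbf 1_{|\Delta|\le R}.
\end{equation}

\smallskip
\emph{Step 4: counting pairs.} Given $y$ and $v_2$, the condition on $\partial_1\Delta_v(y)$
leaves $O(R^\ep)$ values of $v_1$, because $|G_{11}|\sim1$ on $RU$. Hence
\begin{equation}\label{P1}
\#\mathcal P\lesssim R^{2+\ep}A_* .
\end{equation}
We claim that also
\begin{equation}\label{P2}
\#\{(y,v)\in\mathcal P:|\Delta_v(y)|\le R\}\lesssim R^{2+2\ep}\log R .
\end{equation}
Put $\delta:=R^{\ep-1}$. For such a pair, the values of $g_1$ at $y/R$ and $(y+v)/R$ differ by
$O(\delta)$, and so do the values of $g$. This remains true on the squares of side $1/R$
centred at the two points. In the coordinates given by $\Theta$, the count is therefore
\[
\lesssim R^4\meas\big\{(\xi,s,\xi',s'):|\xi-\xi'|\lesssim\delta,\
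|\tilde g(\xi,s')-\tilde g(\xi,s)|\lesssim\delta\big\}.
\]
Fix $\xi$. If $|\partial_2\tilde g|\gtrsim1$, the set of possible $(s,s')$ has measure
$O(\delta)$. If $|\partial_2^2\tilde g|\gtrsim1$, put $r=s'-s$. The function
$s\mapsto\tilde g(\xi,s+r)-\tilde g(\xi,s)$ has derivative $\gtrsim|r|$ in modulus, so that
measure is
\[
\lesssim\int_{|r|\lesssim1}\min\{1,\delta/|r|\}\,dr\lesssim\delta\log R .
\]
The count is thus $O(R^4\delta^2\log R)$, which is \eqref{P2}.

Finally, $A_*(A+Q)\le2AQ$. By \eqref{Fb}, \eqref{P1} and \eqref{P2}, the sum over
$\mathcal P$ in \eqref{red} is $O(AQR^{2+3\ep})$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

We begin with (i). As $\cN_3$ is non-decreasing,
\[
p_3(u-1)-O(R)\le P_3(u)\le p_3(u+1)+O(R)\qquad\text{for }|u|\lesssim R^2 .
\]
The quantities $P_3(G(y))$ and $p_3(G(y)\pm1)$ vanish unless $g(y/R)>-2R^{-2}$. For large $R$
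this confines $y/R$ to any given neighbourhood of $D$. So by \eqref{slice} it suffices to
bound the two sums $\sum_yp_3(G(y)\pm1)$. We cover $D$ by finitely many of the neighbourhoods
from Lemma \ref{lem:adm}, take a smooth partition of unity, and use \eqref{inv}. The factor
$e^{2\pi g(y/R)}$ is absorbed into the weight $w$. The task is then to prove
\begin{equation}\label{goal}
\int|L_3(t)S(t)|\,dt\lesssim R^{3+2\ep}.
\end{equation}

For $0<|t|\le1/R$, partial summation and \eqref{ktest} with $k=2$ in the variable $y_1$ give
$|S(t)|\lesssim R|t|^{-1/2}$. By Lemma \ref{lem:theta} this range contributes
$O(R^{5/2}\cdot R^{1/2})=O(R^3)$.

Since $|S(-t)|=|S(t)|$, in the range $|t|>1/R$ we need only consider $a>0$. Group the
fractions according to $Q\le q<2Q$ and $A\le a<2A$, where $Q\le R$ and $A$ are powers of $2$.
For each $|\beta|\le1/(QR)$, Cauchy--Schwarz and Lemma \ref{lem:mean} give
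\[
\sum_{a,q}|S(a/q+\beta)|\lesssim AQ^{1/2}R^{2+3\ep/2}.
\]
Also $\int(1+R^2|\beta|)^{-3/2}\,d\beta\lesssim R^{-2}$. By Lemma \ref{lem:theta}, one group
contributes
\[
\lesssim\frac QA\Big(1+\frac AQ\Big)^{-2}\frac{R^3}{Q^{3/2}}\cdot R^{-2}\cdot
AQ^{1/2}R^{2+3\ep/2}=\Big(1+\frac AQ\Big)^{-2}R^{3+3\ep/2}.
\]
The sum over $A$ and $Q$ costs a factor $\log^2R$. This proves \eqref{goal}, and (i) follows.

\medskip
Part (ii) is deduced from the following lemma.

\begin{lemma}\label{lem:two}
Let $C\ge1$. Let $\Gamma\in C^1(\R)$ satisfy $0\le\Gamma(0)\le CR^2$ and
$-C\le\Gamma'\le-1/C$, and let $\Gamma'$ have total variation at most $C$. Then
\[
\sum_{m\ge0}r_2(m)\,\cN_2(\Gamma(m))=\pi^2\int_0^\infty\Gamma(u)_+\,du+O_C(R^2\log^2R).
\]
\end{lemma}

\begin{proof}
Write $\cN_2*\eta=M+p$, where $M=\pi u_+*\eta$ and $p=p_2$. Its derivative is
$\sum_mr_2(m)\eta(u-m)$. By monotonicity, the sum in the lemma lies between the two integrals
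\[
\int(M+p)(\Gamma_1(u))\,(M+p)'(u)\,du,\qquad\Gamma_1:=\Gamma\pm(C+1).
\]
We expand this into four terms. Each integrand vanishes unless $u\ge-1$ and
$\Gamma_1(u)\ge-1$. Then $u$ and $\Gamma_1(u)$ are both less than $C'R^2$, with $C'$ depending
only on $C$.

We have $M(u)=\pi u_++O(1)$, and $M'$ increases from $0$ to $\pi$ on $[-1,1]$. Hence
\[
\int M(\Gamma_1)M'=\pi^2\int_0^\infty\Gamma_++O(R^2).
\]
A change of variable in $\int p(\Gamma_1)M'$, and an integration by parts in
$\int M(\Gamma_1)p'$, bring these two terms to the form $\int_{-1}^{C'R^2}p(u)b(u)\,du$. Here
the supremum and the total variation of $b$ are $O(1)$. By the classical bound
$\int_0^XP_2(u)\,du=O(X^{3/4})$ (see \cite[Chapter 3]{Kra88}), both terms are $O(R^{3/2})$.

It remains to treat $\int p(\Gamma_1)p'$. This equals $\int f(\Gamma_1)f'$, where
$f(u)=\chi(u/R^2)p(u)$ and $\chi\in C_c^\infty(\R)$ equals $1$ on $[-1,C']$. By Plancherel's
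theorem, with an absolute constant $c$,
\[
\|f\|_*^2:=\int|t|\,|\widehat f(t)|^2\,dt=c\iint\frac{|f(u)-f(u')|^2}{|u-u'|^2}\,du\,du' .
\]
As $\Gamma_1$ is bi-Lipschitz, the second expression shows that
$\|f\circ\Gamma_1\|_*\lesssim\|f\|_*$. The first gives
\[
\Big|\int f(\Gamma_1)f'\Big|\le2\pi\|f\circ\Gamma_1\|_*\|f\|_*\lesssim\|f\|_*^2 .
\]
Now $\widehat f$ is the convolution of $L_2$ with $R^2\widehat{\chi_1}(R^2\,\cdot)$, where
$\chi_1(u)=\chi(u)e^{2\pi u}$. Also $|t+s|\le(|t|+R^{-2})(1+R^2|s|)$. Minkowski's inequality
and Lemma \ref{lem:theta} therefore yield
\[
\|f\|_*^2\lesssim\int(|t|+R^{-2})|L_2(t)|^2\,dt
\lesssim R^2+R^2\sum_{q\le R}\sum_{a\ge1}\frac1{aq}\Big(1+\frac aq\Big)^{-4}
\lesssim R^2\log^2R .\qedhere
\]
\end{proof}

Let $\cB\in\cK_5$ be $SO(2)\times SO(2)$-invariant. Write its points as
$(x,x',y)\in\R^2\times\R^2\times\R$, and let $D=\{y:(0,0,y)\in\cB\}$. As in the proof of
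Lemma \ref{lem:prof}, the gauge function is a smooth function of $|x|^2$, $|x'|^2$ and $y$.
Its derivatives in the first two arguments are positive on $\partial\cB$. By the implicit
function theorem,
\[
\cB=\{y\in D,\ |x|^2\le u_0(y),\ |x'|^2\le\gamma(|x|^2,y)\}.
\]
Here $u_0$ is smooth on $D$ and vanishes at its endpoints. The function $\gamma$ is smooth on
the compact set $\{y\in D,\ 0\le u\le u_0(y)\}$, with $\partial_u\gamma<0$ and
$\gamma(u_0(y),y)=0$. Extend each $\gamma(\cdot,y)$ to a $C^1$ function on $\R$ which is
affine on either side of $[0,u_0(y)]$.

For $n\in\Z\cap RD$, Lemma \ref{lem:two} applies to $\Gamma(u)=R^2\gamma(u/R^2,n/R)$, with $C$
independent of $n$ and $R$. The number of lattice points of $R\cB$ with last coordinate $n$ is
therefore
\[
R^4V(n/R)+O(R^2\log^2R),\qquad V(y):=\pi^2\int_0^{u_0(y)}\gamma(u,y)\,du .
\]
The number $V(y)$ is the volume of the slice of $\cB$ at height $y$. The function $V$ is
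smooth on $D$, and $V$ and $V'$ vanish at its endpoints. So \eqref{quad} gives
$\sum_nR^4V(n/R)=\vol(\cB)R^5+O(R^3)$. This proves (ii) for $d=5$. For $d=4$ the variable $y$
is absent, and one application of Lemma \ref{lem:two} gives the result.\qed

\begin{thebibliography}{99}

\bibitem{BG97} V.~Bentkus and F.~G\"otze, On the lattice point problem for ellipsoids,
\emph{Acta Arith.} 80 (1997), 101--125.

\bibitem{Bru88} J.~Br\"udern, A problem in additive number theory,
\emph{Math. Proc. Cambridge Philos. Soc.} 103 (1988), 27--33.

\bibitem{Cha98} F.~Chamizo, Lattice points in bodies of revolution,
\emph{Acta Arith.} 85 (1998), 265--277.

\bibitem{CP} F.~Chamizo and C.~Pastor, Lattice points in elliptic paraboloids,
arXiv:1611.04498.

\bibitem{Got04} F.~G\"otze, Lattice point problems and values of quadratic forms,
\emph{Invent. Math.} 157 (2004), 195--226.

\bibitem{Guo12} J.~Guo, On lattice points in large convex bodies,
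\emph{Acta Arith.} 151 (2012), 83--108.

\bibitem{HB99} D.~R.~Heath-Brown, Lattice points in the sphere, in
\emph{Number Theory in Progress}, Vol.~2, de Gruyter, 1999, 883--892.

\bibitem{Hla50} E.~Hlawka, \"Uber Integrale auf konvexen K\"orpern I,
\emph{Monatsh. Math.} 54 (1950), 1--36.

\bibitem{ISS02} A.~Iosevich, E.~Sawyer and A.~Seeger, Mean square discrepancy bounds for the
number of lattice points in large convex bodies, \emph{J. Anal. Math.} 87 (2002), 209--230.

\bibitem{IK04} H.~Iwaniec and E.~Kowalski, \emph{Analytic Number Theory},
Amer. Math. Soc., 2004.

\bibitem{Kra88} E.~Kr\"atzel, \emph{Lattice Points}, Kluwer, 1988.

\bibitem{KN91} E.~Kr\"atzel and W.~G.~Nowak, Lattice points in large convex bodies,
\emph{Monatsh. Math.} 112 (1991), 61--72.

\bibitem{MY26} S.-C.~Mao and S.~Yang, Lattice point counting in Cygan--Kor\'anyi balls on
Heisenberg groups, arXiv:2607.10971.

\bibitem{Mon94} H.~L.~Montgomery, \emph{Ten Lectures on the Interface between Analytic Number
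Theory and Harmonic Analysis}, Amer. Math. Soc., 1994.

\bibitem{Mul99} W.~M\"uller, Lattice points in large convex bodies,
\emph{Monatsh. Math.} 128 (1999), 315--330.

\bibitem{Sch26} S.~Schlie, On the randomized lattice-point count problem, arXiv:2611.16769.

\bibitem{Wal63} A.~Walfisz, \emph{Weylsche Exponentialsummen in der neueren Zahlentheorie},
VEB Deutscher Verlag der Wissenschaften, 1963.

\bibitem{Whi43} H.~Whitney, Differentiable even functions,
\emph{Duke Math. J.} 10 (1943), 159--160.

\end{thebibliography}

\end{document}
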